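\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Good}{\mathcal{G}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\wh}{\widehat}
\newcommand{\nm}[1]{\lVert#1\rVert}

\begin{document}
\title[Lattice points and Epstein zeta values]{Distribution of lattice point counts and Epstein zeta values of random lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a random lattice of covolume one in $\R^n$, and let $n\to\infty$. Str\"ombergsson and S\"odergren proved a central limit theorem for the number of points of $L$ in a set of subexponential volume, and showed that the method of moments breaks down at every exponential rate. We prove that the theorem holds for all symmetric sets of volume up to $(e/2-\delta)^n$, and that the constant $e/2$ is sharp. For balls we find the limit at every volume. We also prove that the central value of the Epstein zeta function of $L$ is asymptotically Gaussian.

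The moments diverge because of a rare set of lattices. Following an idea that Singhal used for sandpile groups, we discard this set before computing them. What remains is a lattice sum of a bounded function with bounded Fourier transform, and we evaluate all cumulants of such sums.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $L$ is a lattice of covolume one in $\R^n$, chosen according to the $\mathrm{SL}_n(\R)$-invariant probability measure. The dual lattice $L^*$ has the same law. Limits are taken as $n\to\infty$, and $\Rightarrow$ denotes convergence in distribution. Let $\omega_n$ be the volume of the unit ball, and put
\[
u=u(x)=\omega_n|x|^n,\qquad \wh f(\xi)=\int_{\R^n}f(x)e^{-2\pi i x\cdot\xi}\,dx .
\]
For a Borel set $\Omega=-\Omega$ of finite volume, define
\[
R(\Omega)=\#\big(\Omega\cap L\setminus\{0\}\big)-\operatorname{vol}(\Omega).
\]
We write $R(V)$ when $\Omega$ is the ball $\{u\le V\}$. This is the error term in the generalized circle problem.

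\begin{theorem}\cite{SS19}\label{thm:SS}
Suppose $V_n\to\infty$ and $\log V_n=o(n)$. If $\Omega_n\subseteq\R^n$ is symmetric of volume $V_n$, then $R(\Omega_n)/\sqrt{2V_n}\Rightarrow N(0,1)$. Moreover, the process $R(tV_n)/\sqrt{2V_n}$, $0\le t\le1$, converges in distribution to Brownian motion.
\end{theorem}

The proof is by moments, and the same paper shows that it cannot go further. For balls of volume $e^{cn}$ and $k\ge3$, the $k$-th moment has the Gaussian limit only up to an explicit threshold $c_k$, and $c_k\to0$.

A motivation for Theorem~\ref{thm:SS} was the Epstein zeta function, which is the meromorphic continuation of $E_n(L,s)=\sum_{v\in L\setminus\{0\}}|v|^{-2s}$. Its functional equation exchanges $(L,s)$ with $(L^*,\frac n2-s)$. S\"odergren \cite{So13} found the limiting distribution of $E_n(L,cn)$ for $\frac14<c<\frac12$. At the central point $c=\frac14$, exponentially many lattice vectors contribute. The papers \cite{So13,SS19} thus leave the following open.

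\begin{question}
How fast may $V_n$ grow in Theorem~\ref{thm:SS}, and what happens beyond that range? What is the limiting distribution of $E_n(L,\frac n4)$?
\end{question}

We answer both parts.

\begin{theorem}\label{thm:sets}
Let $\Omega_n\subseteq\R^n$ be symmetric Borel sets whose volumes satisfy $V_n\to\infty$ and $\limsup V_n^{1/n}<e/2$. Then $R(\Omega_n)/\sqrt{2V_n}\Rightarrow N(0,1)$.
\end{theorem}

\begin{theorem}\label{thm:balls}
Let $V_n\to\infty$ at any rate.
\begin{enumerate}
\item We have
\[
\frac{R(V_n)}{\sigma_n\sqrt{2V_n}}\Rightarrow N(0,1),\qquad\text{where}\quad
\sigma_n^2=\frac2\pi\arcsin\min\Big(1,\frac{e}{2V_n^{1/n}}\Big).
\]
\item Suppose $\frac1n\log V_n\to c<\infty$, and put $\tau_c=\max(0,e^{2c-2}-\frac14)^{1/2}$. Then $R(tV_n)/\sqrt{2V_n}$ converges in distribution in $D[0,1]$ to the continuous centered Gaussian process with covariance
\[
\frac4\pi\sqrt{st}\int_{\tau_c}^\infty\frac{\cos(\tau\log(t/s))}{1+4\tau^2}\,d\tau .
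\]
This process is Brownian motion if and only if $c\le1-\log2$.
\end{enumerate}
\end{theorem}

In particular, $e/2$ cannot be increased in Theorem~\ref{thm:sets}. The variance of $R(V_n)$ is asymptotic to $2V_n$ at every volume, so past the threshold even the second moment gives the wrong normalization.

\begin{theorem}\label{thm:epstein}
We have
\[
\frac{\omega_n^{-1/2}E_n(L,\frac n4)}{\sqrt{2(1-\log2)n}}\Rightarrow N(0,1).
\]
More generally, let $t_n$ be real numbers with either $t_n=0$ for all $n$, or $|t_n|\to\infty$. Put $\ell_n=1+\log|\frac12+\frac{2it_n}{n}|$ and $s=\frac n4+it_n+\frac{\zeta}{2\ell_n}$. Then, as random holomorphic functions of $\zeta$ on any fixed disc,
\[
\frac{\omega_n^{-2s/n}E_n(L,s)}{\sqrt{2n\ell_n}}\Rightarrow\int_0^1e^{-\zeta x}\,dB(x).
\]
Here $B$ is a real Brownian motion in the first case and a complex one in the second, with $\E|B(1)|^2=1$.
\end{theorem}

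\subsection{Linear statistics}

For $f\in L^1(\R^n)$, put
\[
Sf=Sf(L)=\sum_{v\in L\setminus\{0\}}f(v)-\int f .
\]
Siegel's formula \cite{Si45} says that $\E[Sf]=0$. For $n\ge3$ and $f,g\in L^1\cap L^2$, Rogers' formula \cite{Ro55} gives
\begin{equation}\label{eq:cov}
\E[Sf\cdot Sg]=\sum_{\substack{a\ge1,\ b\ne0\\ \gcd(a,b)=1}}\int f(ax)g(bx)\,dx .
\end{equation}
Each term is at most $|ab|^{-n/2}\nm f_2\nm g_2$ in absolute value. Hence $\E|Sf|^2\ll\nm f_2^2$ uniformly in $n$, and $S$ extends continuously to $L^2(\R^n)$. Poisson summation shows that
\begin{equation}\label{eq:poisson}
Sf(L)=S\wh f(L^*)
\end{equation}
for Schwartz functions. By continuity, this holds almost surely for each $f\in L^2$.

We determine the asymptotic law of $Sf$ with no regularity or growth assumption on $f$. Let $\Psi(y)=e^{iy}-1-iy+y^2/2$, and for real even $f\in L^2(\R^n)$ define
\[
\Xi(f)=-\nm f_2^2+\frac12\int\Psi(2f)+\frac12\int\Psi(2\wh f\,).
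\]

\begin{theorem}\label{thm:universal}
Fix $K>0$. Uniformly over real even $f\in L^2(\R^n)$ with $\nm f_2\le K$,
\[
\E[e^{iSf}]=e^{\Xi(f)}+o(1).
\]
\end{theorem}

\subsection{Previous results}

Rogers \cite{Ro56} proved a Poisson limit for sets of fixed volume. S\"odergren \cite{So11} proved that the values of $u$ at the shortest vectors of $L$ converge to a Poisson process, and Kim \cite{Ki20} treated volumes growing linearly with $n$. Str\"ombergsson and S\"odergren \cite{SS22} showed that the Poisson processes of $L$ and $L^*$ are independent in the limit. The two integrals in $\Xi$ correspond to these two processes. Alam, Ghosh and Han \cite{AGH} obtained analogues of Theorem~\ref{thm:SS} for affine lattices and congruence conditions. To our knowledge, no limit law was known at any volume $e^{cn}$ with $c>0$.

The study of $E_n(L,s)$ for random $L$ in large dimension goes back to Sarnak and Str\"ombergsson \cite{SaSt}. In fixed dimension, it is known that the mean square of $R(V)$ over a compact set of lattices is much smaller than over all lattices; see Kelmer \cite{Ke17}.

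Section~\ref{sec:strategy} describes the method and reduces Theorems~\ref{thm:sets} and~\ref{thm:universal} to a formula for cumulants. That formula is proved in Sections~\ref{sec:setup} and~\ref{sec:moments}. Balls are treated in Section~\ref{sec:balls} and the zeta function in Section~\ref{sec:epstein}. Section~\ref{sec:raw} exhibits the divergence of the unrestricted moments, and Section~\ref{sec:tech} collects the classical tools that we use.

\section{Strategy}\label{sec:strategy}

Singhal \cite{Sin26} met a similar obstacle for sandpile groups of random directed bipartite graphs. There the moments diverge because of rare graphs with an unusual degree statistic. He removes those graphs, computes every moment on the rest, and appeals to uniqueness in the moment problem. We follow the same plan.

In our setting, the rare event is that $L$ meets the set where $f$ is large, or that $L^*$ meets the set where $\wh f$ is large. Off this event, we may replace $f$ by a function that is controlled in the norm
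\[
\nm f_*=\max\big(\nm f_2,\nm f_\infty,\nm{\wh f\,}_\infty\big).
\]
The new function oscillates, and we have no bound for its $L^1$ norm. We therefore cannot estimate the terms of Rogers' formula by taking absolute values. Instead, in each term we pass to the Fourier transform in a subset of the variables, chosen by the matroid union theorem. This leads to the following result, in which $\kappa_k$ is the $k$-th cumulant.

\begin{proposition}\label{prop:cumulants}
For each $k\ge2$ there is $\eta>0$ such that, for all large $n$ and all real even $f$ with $\nm f_*\le1$,
\[
\kappa_k(Sf)=O_k(e^{-\eta n})+
\begin{cases}
2\nm f_2^2&\text{if }k=2,\\
2^{k-1}\big(\int f^k+\int\wh f^{\,k}\big)&\text{if }k\ge3.
\end{cases}
\]
In particular, for even $k$ and large $n$, we have $\E[(Sf)^k]\ll_k\nm f_*^k$ for all real even $f$.
\end{proposition}

\subsection{General test functions}

\begin{proof}[Proof of Theorem~\ref{thm:universal} assuming Proposition~\ref{prop:cumulants}]
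Implied constants may depend on $K$. Fix $M\ge1$ and put
\[
a=f\one_{|f|>M},\qquad b=\wh f\,\one_{|\wh f|>M},\qquad g=f-a-\wh b .
\]
Then $\nm a_1+\nm b_1\ll1/M$. Since $\wh g=\wh f-b-\wh a$, we get $\nm g_*\ll M$.

The sets $\{|f|>M\}$ and $\{|\wh f|>M\}$ have volume $O(M^{-2})$. So with probability $1-O(M^{-2})$, the first misses $L\setminus\{0\}$ and the second misses $L^*\setminus\{0\}$. On this event \eqref{eq:poisson} gives $Sf=Sg-\int a-\int b$. Hence
\begin{equation}\label{eq:trunc1}
\E[e^{iSf}]=\E[e^{iSg}]+O(1/M).
\end{equation}

Next we compare $\Xi(f)$ with $\Xi(g)$. Expanding the square gives
\[
\nm g_2^2=\nm f_2^2-\nm a_2^2-\nm b_2^2+2\langle a,\wh b\rangle,
\qquad|\langle a,\wh b\rangle|\le\nm a_1\nm b_1 .
\]
We have $\Psi(y)=y^2/2+O(|y|)$ and $|\Psi'(y)|\le y^2/2$. Since $a$ and $f-a$ have disjoint supports, and $\nm{\wh b}_\infty\ll1/M$, it follows that
\begin{align*}
\tfrac12\int\Psi(2f)&=\nm a_2^2+\tfrac12\int\Psi(2(f-a))+O(1/M)\\
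&=\nm a_2^2+\tfrac12\int\Psi(2g)+O(1/M).
\end{align*}
The same holds with $\wh f,b,\wh g$ in place of $f,a,g$. Therefore
\begin{equation}\label{eq:trunc2}
\Xi(f)=\Xi(g)+O(1/M).
\end{equation}

Now take any sequence of functions $f$, with $n\to\infty$. Pass to a subsequence along which $\int g^k$ and $\int\wh g^{\,k}$ converge for every $k\ge2$. By Proposition~\ref{prop:cumulants}, each $\kappa_k(Sg)$ converges, to a limit of size $O(M)^k$. The limiting moments then have an entire exponential generating function, so they determine a unique law, and $Sg$ converges to it. As
\[
\Xi(g)=\frac{i^2}{2!}\,2\nm g_2^2+\sum_{k\ge3}\frac{i^k}{k!}\,2^{k-1}\int(g^k+\wh g^{\,k}),
\]
we get $\E[e^{iSg}]-e^{\Xi(g)}\to0$. The sequence was arbitrary, so this convergence is uniform in $f$. Combine it with \eqref{eq:trunc1}, \eqref{eq:trunc2} and the bound $\Xi(f)=O(1)$, and let $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sets} assuming Theorem~\ref{thm:universal}]
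Let $f=V_n^{-1/2}\one_{\Omega_n}$. Take $\frac1p=\frac12+\delta$ and $\frac1q=\frac12-\delta$ with $0<\delta\le\frac16$. The constant in Lemma~\ref{lem:analysis}(1) satisfies $\log A_p=-\delta\log(e/2)+O(\delta^2)$. So for a small fixed $\delta$,
\[
\nm f_q=V_n^{-\delta}\to0,\qquad\nm{\wh f\,}_q\le A_p^nV_n^\delta\to0 .
\]
Since $2<q\le3$, we have $|\Psi(y)|\ll|y|^q$. Hence $\Xi(\lambda f)\to-\lambda^2$ for each real $\lambda$, and $Sf\Rightarrow N(0,2)$.
\end{proof}

\subsection{Radial test functions}

For very large balls and for the zeta function, the normalized test functions are not bounded in $L^2$. There we use an explicit good event. Let $\varepsilon=1/\log n$, and let $\Good$ be the event that neither $L$ nor $L^*$ has a nonzero vector with $u\le\varepsilon$. By Siegel's formula, $\PP[\Good]\ge1-2\varepsilon$.

\begin{corollary}\label{cor:gauss}
Let $g_n$ be real and even, with $\nm{g_n}_2\to\sigma$ and $\nm{g_n}_\infty+\nm{\wh g_n}_\infty\to0$. Suppose that $Y_n=Sg_n+o(1)$ on $\Good$, with a deterministic error. Then every conditional moment $\E[Y_n^k\mid\Good]$ converges to the corresponding moment of $N(0,2\sigma^2)$, and $Y_n\Rightarrow N(0,2\sigma^2)$.
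\end{corollary}

\begin{proof}
For $k\ge3$ we have $\int|g_n|^k\le\nm{g_n}_\infty^{k-2}\nm{g_n}_2^2\to0$, and likewise for $\wh g_n$. By Proposition~\ref{prop:cumulants}, the moments of $Sg_n$ tend to the Gaussian ones. By Cauchy--Schwarz, the complement of $\Good$ contributes $o(1)$ to each of them. Both claims follow.
\end{proof}

\section{Setup for the moment computation}\label{sec:setup}

Fix $k\ge2$, and let $n$ be large in terms of $k$. In this section and the next, $f$ is real and even with $\nm f_*\le1$. Thus $f$ and $\wh f$ have $L^q$ norm at most $1$ for all $2\le q\le\infty$. We write $\mathbf e(y)=\exp(2\pi\sqrt{-1}\,y)$, so that $i$ is free to be an index.

We may assume that $f$ is Schwartz. Indeed, convolving with a Gaussian probability density and then multiplying by $e^{-\delta|x|^2}$ does not increase $\nm f_*$. This gives Schwartz functions $f_m\to f$ in $L^2$. For fixed $n$, the Schwartz case bounds $\E[(Sf_m)^{2k}]$ uniformly in $m$. So both sides of Proposition~\ref{prop:cumulants} pass to the limit.

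\subsection{Rogers' formula}

Let $W\subseteq\Q^k$ be a subspace of dimension $d$. Choose a $d\times k$ matrix whose rows form a basis of $W\cap\Z^k$, and call its columns $c_1,\dots,c_k\in\Z^d$. Viewing $x\in(\R^n)^d$ as an $n\times d$ matrix, put
\[
T_W(f)=\int_{(\R^n)^d}\prod_{m=1}^kf(xc_m)\,dx .
\]
Every $k$-tuple of vectors of $L$ equals $(xc_1,\dots,xc_k)$ for a unique $W$ and a unique linearly independent $d$-tuple $x$ in $L$. For $d<n$, the expected sum of a function over such tuples $x$ is its integral \cite{Si45,Ro55}. Hence
\[
\E\Big[\Big(\sum_{v\in L}f(v)\Big)^k\Big]=\sum_WT_W(f).
\]
The sum converges absolutely for large $n$, since $T_W(|f|)\ll_fP^{-n}$, where $P$ is the largest absolute value of a $d\times d$ minor.

We say that $W$ \emph{splits along} $U\subseteq[k]$ if $W=(W\cap\Q^U)\oplus(W\cap\Q^{U^c})$. It is \emph{connected} if it splits only along $\emptyset$ and $[k]$. Every $W$ is uniquely a direct sum of connected subspaces on the blocks of a partition of $[k]$, and $T_W$ factors accordingly. The relation between moments and cumulants gives
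\begin{equation}\label{eq:connected}
\kappa_k(Sf)=\sum_{W\text{ connected}}T_W(f).
\end{equation}

\subsection{Bases and tight sets}

For $U\subseteq[k]$, let $\rk U$ be the rank of $(c_m)_{m\in U}$. A \emph{basis of $U$} is a subset of $U$ whose size and rank both equal $\rk U$. A \emph{basis} means a basis of $[k]$. For $|J|=d$, put $p(J)=|\det(c_m)_{m\in J}|$.

For each $W$, fix bases $I,I'$ with $|I\cup I'|$ as large as possible. Write $c_j=\sum_{i\in I}C_{ij}c_i$ for $j\notin I$. For $X\subseteq I$ and $Y\subseteq I^c$ of equal size,
\begin{equation}\label{eq:minors}
|\det C_{X,Y}|=p\big((I\setminus X)\cup Y\big)/p(I).
\end{equation}
An \emph{exchange} is a pair $(i,j)$ with $C_{ij}\ne0$. It gives a basis $I-i+j$. Let $h(W)$ be the maximum of $p(I)$ and of $p(I-i+j)$ over all exchanges. The space $W$ is determined by $I$, $p(I)$ and the integers $p(I)C_{ij}$, so
\begin{equation}\label{eq:count}
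\#\{W:h(W)=h\}\le2^k(2h+1)^{k^2}.
\end{equation}

Call $U\subseteq[k]$ \emph{tight} if it minimizes $2\rk U-|U|$. Call an exchange $(i,j)$ \emph{separated} if some tight set contains $i$ but not $j$.

\begin{lemma}\label{lem:tight}
If $U$ is tight, then $I\cap U$ and $I'\cap U$ are disjoint bases of $U$, and $U^c\subseteq I\cup I'$.
\end{lemma}

\begin{proof}
We have $|I\cup I'|\le|I\cap U|+|I'\cap U|+|U^c|\le2\rk U+|U^c|$. By Lemma~\ref{lem:matroid}(1), equality holds throughout.
\end{proof}

\begin{lemma}\label{lem:four}
Let $(i,j)$ be an exchange that is not separated, and let $U$ be a tight set containing $i$ and $j$. Then there are bases $J_1,\dots,J_4$ of $U$ such that $J_1=(I\cap U)-i+j$ and each index lies in at most two of them.
\end{lemma}

\begin{proof}
Put $A=I\cap U$. Let $D\subseteq U$, and put $r=\rk U-\rk(U\setminus D)$. By Lemma~\ref{lem:matroid}(2), applied with multiplicities $2-\one_{J_1}$, it suffices to show that $2|D|-|J_1\cap D|\ge3r$.

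Every basis of $U$ has at least $r$ elements in $D$. By Lemma~\ref{lem:tight}, both $|A\cap D|$ and $|D\setminus A|$ are at least $r$. So
\[
2|D|-|A\cap D|=|A\cap D|+2|D\setminus A|\ge3r .
\]
Equality forces $|D|=2r$, in which case $U\setminus D$ is tight. Replacing $A$ by $J_1$ lowers the left side by at most one, and does so only if $j\in D$ and $i\notin D$. Then $U\setminus D$ contains $i$ but not $j$. It is therefore not tight, and the inequality was strict.
\end{proof}

\subsection{Partial Fourier transforms}

Suppose that $A=I\cap U$ is a basis of $U$, and put $B=U^c\setminus I$. Then
\begin{equation}\label{eq:zero}
C_{ij}=0\quad\text{whenever }j\in U\text{ and }i\notin U .
\end{equation}
In $T_W(f)$, take $x_i=xc_i$ for $i\in I$ as new variables. Apply Fourier inversion to the factors indexed by $B$, and integrate over the $x_i$ with $i\in I\setminus U$. Using \eqref{eq:zero} and the evenness of $f$, we get
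\begin{equation}\label{eq:mixed}
T_W(f)=p(I)^{-n}\iint F(x)G(\xi)\,\mathbf e\Big(\sum_{i\in A,\,j\in B}C_{ij}\,x_i\cdot\xi_j\Big)\,dx\,d\xi,
\end{equation}
where $x\in(\R^n)^A$, $\xi\in(\R^n)^B$, and
\begin{align*}
F(x)&=\prod_{i\in A}f(x_i)\prod_{j\in U\setminus I}f\Big(\sum_{i\in A}C_{ij}x_i\Big),\\
G(\xi)&=\prod_{j\in B}\wh f(\xi_j)\prod_{i\in I\setminus U}\wh f\Big(\sum_{j\in B}C_{ij}\xi_j\Big).
\end{align*}
The factors of $F$ are indexed by $U$, and those of $G$ by $U^c$.

The bases of $W^\perp$ are the complements of the bases of $W$, with the same values of $p$. So the case $U=\emptyset$ of \eqref{eq:mixed} says that
\begin{equation}\label{eq:dual}
T_W(f)=T_{W^\perp}(\wh f\,).
\end{equation}
When we use this duality, we equip $W^\perp$ with the complements of $I$ and $I'$. The rank of $U^c$ for $W^\perp$ is $|U^c|+\rk U-d$, so tight sets are replaced by their complements. An exchange $(i,j)$ becomes $(j,i)$. Separation, connectedness and $h$ are preserved.

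\section{The moment computation}\label{sec:moments}

\subsection{Main term}

A connected $W$ has $1\le d\le k-1$. The connected spaces with $d=1$ and $h(W)=1$ are the $2^{k-1}$ lines spanned by $(1,\pm1,\dots,\pm1)$. Each contributes $\int f^k$ to \eqref{eq:connected}. Those with $d=k-1$ and $h(W)=1$ are their orthogonal complements, and each contributes $\int\wh f^{\,k}$ by \eqref{eq:dual}. The two families coincide for $k=2$ and are disjoint for $k\ge3$. This gives the main term of Proposition~\ref{prop:cumulants}.

\subsection{Error term}

The remaining connected spaces have $h(W)\ge2$ or $2\le d\le k-2$.

\begin{lemma}\label{lem:height}
For every $W$ we have $|T_W(f)|\le h(W)^{-n/4}$. If $W$ has a separated exchange, then also $|T_W(f)|\le(16/27)^{n/8}$.
\end{lemma}

\begin{proof}
Let $U$ be tight, and use \eqref{eq:mixed}. Let $N$ be the intersection of $\Z^d$ with the span of $(c_m)_{m\in U}$. If $J$ is a basis and $J\cap U$ is a basis of $U$, then
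\[
p(J)=p_1(J\cap U)\,p_2(J\setminus U),
\]
where the positive integers $p_1$ and $p_2$ are absolute determinants in $N$ and in $\Z^d/N$.

Let $F'$ be the product of the factors of $F$ indexed by $I'\cap U$. Let $G'$ be the product of the factors of $G$ indexed by $U^c\setminus I'$. By Lemma~\ref{lem:tight}, these index sets are disjoint from $A$ and $B$ respectively. Thus
\begin{equation}\label{eq:FG}
|F|\le|F'|\prod_{i\in A}|f(x_i)|,\qquad|G|\le|G'|\prod_{j\in B}|\wh f(\xi_j)| .
\end{equation}
By \eqref{eq:minors} and a change of variables,
\[
\nm{F'}_2\le\Big(\frac{p_1(I'\cap U)}{p_1(A)}\Big)^{-n/2},\qquad
\nm{G'}_2\le\Big(\frac{p_2(I'\setminus U)}{p_2(I\setminus U)}\Big)^{-n/2}.
\]
Cauchy--Schwarz gives $\nm F_1\le\nm{F'}_2$ and $\nm G_1\le\nm{G'}_2$. Hence
\begin{equation}\label{eq:basic}
|T_W(f)|\le p(I)^{-n}\nm{F'}_2\nm{G'}_2\le\big(p(I)p(I')\big)^{-n/2}\le p(I)^{-n/4}.
\end{equation}
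It remains to consider each exchange $(i,j)$.

\emph{Case 1: $(i,j)$ is separated.} Choose the tight set $U$ so that $i\in A$ and $j\in B$. By H\"older's inequality and Lemma~\ref{lem:analysis}(1),
\[
\Big|\iint\varphi(x)\psi(\xi)\,\mathbf e(C_{ij}x\cdot\xi)\,dx\,d\xi\Big|
\le(16/27)^{n/8}|C_{ij}|^{-n/4}\nm\varphi_{4/3}\nm\psi_{4/3}.
\]
Apply this to the variables $x_i,\xi_j$ in \eqref{eq:mixed}, with all others fixed. Each of the other phases involves at most one of $x_i,\xi_j$, and is absorbed into $\varphi$ or $\psi$. By \eqref{eq:FG},
\[
\nm F_{L^{4/3}(dx_i)}\le\nm f_4\,\nm{F'}_{L^2(dx_i)}\prod_{m\in A\setminus\{i\}}|f(x_m)| .
\]
The integral of this over the other variables is at most $\nm{F'}_2$. The same argument applies to $G$. As in \eqref{eq:basic}, we obtain
\[
|T_W(f)|\le(16/27)^{n/8}\big(|C_{ij}|\,p(I)\big)^{-n/4}=(16/27)^{n/8}\,p(I-i+j)^{-n/4}.
\]

\emph{Case 2: $(i,j)$ is not separated.} By \eqref{eq:zero}, a tight set $U$ contains both of $i,j$ or neither. By duality, we may assume that it contains both. Take $J_1,\dots,J_4$ from Lemma~\ref{lem:four}.

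If an index lies in $\mu\in\{1,2\}$ of these sets, split the corresponding factor of $|F|$ into $\mu$ equal powers, one for each set. Bound the other factors by $1$. H\"older's inequality with four exponents equal to $4$ then involves only the norms $\nm f_{4/\mu}\le1$, and gives
\[
\nm F_1\le\prod_{a=1}^4\Big(\frac{p_1(J_a)}{p_1(A)}\Big)^{-n/4}\le p_1(A)^n\,p_1(J_1)^{-n/4}.
\]
Also $\nm G_1\le p_2(I\setminus U)^{n/2}$. Therefore
\[
|T_W(f)|\le p_1(J_1)^{-n/4}p_2(I\setminus U)^{-n/2}\le p(I-i+j)^{-n/4}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:middle}
Let $W$ be connected with $2\le d\le k-2$. There is $\eta>0$, depending only on $W$, such that $|T_W(f)|\le e^{-\eta n}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:height}, we may assume that no exchange is separated. Together with \eqref{eq:zero}, this shows that $W$ splits along every tight set. So $\emptyset$ or $[k]$ is tight, and by duality we may assume that $[k]$ is.

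Then $I$ and $I'$ are disjoint. Average the quadruple $(I,I,I',I')$ and the quadruples that Lemma~\ref{lem:four} provides for all exchanges. We get weights $w_J\ge0$ on the bases, with sum $1$, which are positive on $I$ and on every $I-i+j$. They satisfy
\[
\theta_m:=\sum_{J\ni m}w_J\le\tfrac12\qquad\text{for all }m .
\]
No $c_m$ vanishes, since $W$ is connected. So each $j\notin I$ occurs in an exchange, and all $\theta_m$ are positive. By Lemma~\ref{lem:analysis}(2), $|T_W(f)|\le D^{n/2}$, where
\[
D=\sup_{\lambda_1,\dots,\lambda_k>0}\frac{\prod_m\lambda_m^{\theta_m}}{\det Q},\qquad Q=\sum_m\theta_m\lambda_mc_mc_m^{\mathsf T}.
\]
We must show that $D<1$.

Put $y_m=\sqrt{\lambda_m}\,Q^{-1/2}c_m$ and $P_J=\sum_{m\in J}y_my_m^{\mathsf T}$. Then $\sum_Jw_JP_J$ is the identity matrix, and $\det P_J=p(J)^2\prod_{m\in J}\lambda_m/\det Q$. Hence
\[
\frac{\prod_m\lambda_m^{\theta_m}}{\det Q}\le\prod_J(\det P_J)^{w_J}
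=\exp\Big(-\sum_Jw_J\big(\operatorname{tr}P_J-d-\log\det P_J\big)\Big).
\]
Each bracket is the sum of $z-1-\log z\ge0$ over the eigenvalues $z$ of $P_J$. Suppose that $D\ge1$. Then along some sequence of $\lambda$, every $P_J$ with $w_J>0$ tends to the identity. Equivalently, the Gram matrix of $(y_m)_{m\in J}$ tends to the identity.

Since $W$ is connected and $d\ge2$, some $j$ occurs in two exchanges $(i,j)$ and $(i',j)$. Otherwise every $c_j$ would be parallel to one of the $c_i$, and $W$ would split. Taking $J=I-i+j$ and $J=I-i'+j$, we find that $|y_j|\to1$ and $y_j\cdot y_m\to0$ for every $m\in I$. This is impossible, because $(y_m)_{m\in I}$ is asymptotically an orthonormal basis of $\R^d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cumulants}]
By \eqref{eq:count} and Lemma~\ref{lem:height}, the spaces with $h(W)\ge2$ contribute $O_k(2^{-n/4})$ to \eqref{eq:connected}. There are finitely many connected spaces with $h(W)=1$. Each either belongs to the main term or is covered by Lemma~\ref{lem:middle}.
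\end{proof}

This completes the proofs of Theorems~\ref{thm:sets} and~\ref{thm:universal}.

\section{Balls}\label{sec:balls}

\begin{proof}[Proof of Theorem~\ref{thm:balls}]
Write $V=V_n$, $\sigma=\sigma_n$ and $\nu=n/2$. Stirling's formula gives
\begin{equation}\label{eq:stirling}
\log(\pi\omega_n^{-2/n})=\log\frac n{2e}+O\Big(\frac{\log n}n\Big).
\end{equation}
Put $\rho=\frac{4\pi}n\omega_n^{-2/n}V^{1/n}$. Then $\rho\sim\frac2eV^{1/n}$ and $\sigma^2\asymp1/\max(1,\rho)$. In particular, $\sigma^2V\to\infty$.

For $0\le t\le1$, let $f_t=\one_{u\le tV}/(\sigma\sqrt V)$. In terms of the Bessel function $J_\nu$,
\begin{equation}\label{eq:ballhat}
\wh f_t=\sigma^{-1}(t/u)^{1/2}J_\nu(\nu z),\qquad z=\rho\,(tu)^{1/n}.
\end{equation}
We have $\max(1,z)\ge\max(1,\rho)\min(1,(tu)^{1/n})$. So Lemma~\ref{lem:bessel}(1) gives
\[
|\wh f_t|\ll n^{-1/3}\max(1,u^{-3/4}).
\]
Put $b_t=\wh f_t\one_{u\le\varepsilon}$ and $g_t=f_t-\wh b_t$. Then $\nm{b_t}_1$, $\nm{g_t}_\infty$ and $\nm{\wh g_t}_\infty$ tend to zero uniformly in $t$. By \eqref{eq:poisson},
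\begin{equation}\label{eq:ballgood}
\frac{R(tV)}{\sigma\sqrt V}=Sg_t-\int b_t\qquad\text{almost surely on }\Good .
\end{equation}

Fix $s,t\in(0,1]$. By Plancherel and \eqref{eq:ballhat},
\[
\langle g_s,g_t\rangle=\frac{n\sqrt{st}}{\sigma^2}\int_{\rho(s\varepsilon)^{1/n}}^\infty J_\nu(\nu z)J_\nu\big(\nu z(t/s)^{1/n}\big)\frac{dz}z .
\]
Moving the lower limit to $\rho$ changes this by $O(n^{-2/3}|\log(s\varepsilon)|)=o(1)$. Lemma~\ref{lem:bessel}(2) now gives $\nm{g_1}_2\to1$, and part (1) follows from Corollary~\ref{cor:gauss}.

In part (2), we have $\rho\to2e^{c-1}$, and $\sigma$ has a positive limit. Apply Corollary~\ref{cor:gauss} to linear combinations of the $g_t$. By Lemma~\ref{lem:bessel}(3), the finite-dimensional distributions converge to those stated.

For tightness, put $m=\lfloor V^{3/4}\rfloor$. Suppose $t-s\ge1/m$, and let $g=g_t-g_s$. Then
\[
\nm g_2\le\nm{f_t-f_s}_2\ll\sqrt{t-s},\qquad
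\nm g_\infty\ll V^{-1/2}+\sqrt\varepsilon\,\nm{f_t-f_s}_2\ll\sqrt{t-s}.
\]
The identity $(x^\nu J_\nu(x))'=x^\nu J_{\nu-1}(x)$ gives
\[
\partial_t\wh f_t=\tfrac12\sigma^{-1}(tu)^{-1/2}zJ_{\nu-1}(\nu z).
\]
By Lemma~\ref{lem:bessel}(1), this is $O(t^{-1/2})$ for $u>\varepsilon$. So $\nm{\wh g}_\infty\ll\sqrt{t-s}$ as well, and Proposition~\ref{prop:cumulants} yields
\[
\E[(Sg_t-Sg_s)^4]\ll(t-s)^2 .
\]
By Kolmogorov's criterion, the piecewise linear process taking the value $Sg_t$ at each $t\in\frac1m\Z\cap[0,1]$ is tight in $C[0,1]$.

If $t$ lies between consecutive grid points $t'$ and $t''$, then monotonicity of the counting function gives
\[
R(t'V)-V/m\le R(tV)\le R(t''V)+V/m .
\]
Since $V/m=o(\sqrt V)$, it follows from \eqref{eq:ballgood} and tightness that the uniform distance between the piecewise linear process and $R(tV)/(\sigma\sqrt V)$ tends to zero in probability. This proves the convergence in part (2).

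If $\tau_c=0$, the covariance equals $\sqrt{st}\,e^{-|\log(t/s)|/2}=\min(s,t)$. If $\tau_c>0$, the variance at $t=1$ is less than $1$.
\end{proof}

\section{The Epstein zeta function}\label{sec:epstein}

For $0<\re\beta<1$, put $Z(\beta)=\omega_n^{-\beta}E_n(L,n\beta/2)$. This is the continuation of $\sum_{v\ne0}u(v)^{-\beta}$. Define
\[
q(\beta)=\frac{(\pi\omega_n^{-2/n})^{n\beta/2}}{\Gamma(n\beta/2)},\qquad
\gamma(\beta)=\frac{q(\beta)}{q(1-\beta)},
\]
and
\[
\varphi_\beta(x)=q(\beta)\int_1^\infty e^{-\pi y|x|^2}y^{n\beta/2-1}\,dy .
\]
The function $\varphi_\beta$ is integrable. Splitting the gamma integral and the theta integral at $y=1$ gives the classical identities
\[
u^{-\beta}=\varphi_\beta+\gamma(\beta)\wh\varphi_{1-\beta},\qquad
Z(\beta)=S\varphi_\beta(L)+\gamma(\beta)S\varphi_{1-\beta}(L^*).
\]
In the second, the two polar terms are the integrals subtracted in the definition of $S$.

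Let $a_\beta=u^{-\beta}\one_{u\le\varepsilon}$. Then $\varphi_\beta-a_\beta$ is bounded and rapidly decreasing, locally uniformly in $\beta$. Hence
\[
g_\beta:=(\varphi_\beta-a_\beta)+\gamma(\beta)(\wh\varphi_{1-\beta}-\wh a_{1-\beta})
\]
is a holomorphic function of $\beta$ with values in $L^2$. It satisfies
\begin{equation}\label{eq:gbeta}
g_\beta=u^{-\beta}\one_{u>\varepsilon}-\gamma(\beta)\wh a_{1-\beta},\qquad
\wh g_\beta=\gamma(\beta)u^{\beta-1}\one_{u>\varepsilon}-\wh a_\beta .
\end{equation}
By \eqref{eq:poisson}, almost surely
\begin{equation}\label{eq:Zsplit}
Z(\beta)=Sg_\beta(L)+Sa_\beta(L)+\gamma(\beta)Sa_{1-\beta}(L^*).
\end{equation}
This is a form of the usual truncation of an Eisenstein series, and the next lemma plays the role of the Maass--Selberg relation.

Put $\tau=2t_n/n$, $\beta_0=\frac12+i\tau$ and $\Lambda=n\ell_n$. Note that $\Lambda\ge(1-\log2)n$. The point $s$ of Theorem~\ref{thm:epstein} corresponds to $\beta=\beta_0+\zeta/\Lambda$.

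\begin{lemma}\label{lem:MS}
Uniformly for bounded $\zeta$, we have $Z(\beta)=Sg_\beta+O(1)$ on $\Good$, and
\[
\nm{g_\beta}_\infty+\nm{\wh g_\beta}_\infty\ll\log n,\qquad
\nm{g_\beta-u^{-\beta}\one_{1<u<e^\Lambda}}_2=o(\sqrt\Lambda).
\]
\end{lemma}

\begin{proof}
We use \eqref{eq:stirling} and the estimate $\Gamma'(z)/\Gamma(z)=\log z+O(1/|z|)$ for $\re z>0$. For $w=\beta_0+O(1/n)$, they give
\begin{equation}\label{eq:logder}
\frac{\gamma'(w)}{\gamma(w)}=-n-\frac n2\big(\log w+\log(1-w)\big)+O(\log n)=-\Lambda+O(\log n).
\end{equation}
Since $|\gamma|=1$ on the line $\re w=\frac12$, we get $\gamma(\beta)=O(1)$. Also $\nm{a_\beta}_1+\nm{a_{1-\beta}}_1=O(1)$. The first two claims now follow from \eqref{eq:Zsplit} and \eqref{eq:gbeta}.

For a radial $f\in L^2$, viewed as a function of $u$, let $\mathcal Mf(w)=\int_0^\infty f\,u^{w-1}du$ be its Mellin transform on $\re w=\frac12$. Then
\[
\nm f_2^2=\frac1{2\pi}\int|\mathcal Mf(w)|^2\,|dw|,\qquad
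\mathcal M\wh f(w)=\frac{\mathcal Mf(1-w)}{\gamma(w)}.
\]
The second formula holds for Gaussians, hence for all radial $f\in L^2$. When $\re\beta>\frac12$, both terms of $g_\beta$ in \eqref{eq:gbeta} lie in $L^2$, and we find
\[
\mathcal Mg_\beta(w)=\frac{\varepsilon^{w-\beta}-\varepsilon^{\beta-w}\gamma(\beta)/\gamma(w)}{\beta-w}.
\]
Both sides are $L^2$-valued holomorphic functions of $\beta$, so the formula holds in the whole strip.

Write $w=\beta_0+i\xi/\Lambda$ with $\xi\in\R$. The numerator is $O(1)$ for all $\xi$. By \eqref{eq:logder}, it tends to $1-e^{-(\zeta-i\xi)}$ locally uniformly in $\zeta$ and $\xi$. Using the maximum principle in $\zeta$ near $\zeta=i\xi$, we get
\[
\frac{\mathcal Mg_\beta(w)}\Lambda\longrightarrow\frac{1-e^{-(\zeta-i\xi)}}{\zeta-i\xi}
\]
locally uniformly. The left side is $O(1/(1+|\xi|))$, so the convergence also holds in $L^2(d\xi)$. The right side is exactly $\Lambda^{-1}$ times the Mellin transform of $u^{-\beta}\one_{1<u<e^\Lambda}$. Since $|dw|=d\xi/\Lambda$, the last claim follows.
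\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:epstein}]
Fix finitely many complex numbers $\zeta_j$ and $\lambda_j$. Put $\beta_j=\beta_0+\zeta_j/\Lambda$ and $P(x)=\sum_j\lambda_je^{-\zeta_jx}$, and let
\[
g=\frac{\re\sum_j\lambda_jg_{\beta_j}}{\sqrt{2\Lambda}},\qquad
Y=\frac{\re\sum_j\lambda_jZ(\beta_j)}{\sqrt{2\Lambda}}.
\]
By Lemma~\ref{lem:MS}, $Y=Sg+o(1)$ on $\Good$, and $\nm g_\infty+\nm{\wh g}_\infty\to0$. The same lemma and the substitution $u=e^{\Lambda x}$ give
\[
2\nm g_2^2=\int_0^1\big(\re(e^{-i\tau\Lambda x}P(x))\big)^2dx+o(1).
\]
If $t_n=0$, this tends to $\int_0^1(\re P)^2$. If $|t_n|\to\infty$, then $|\tau|\Lambda\to\infty$, and it tends to $\frac12\int_0^1|P|^2$. In each case the limit is the variance of $\re\int_0^1P\,dB$. Corollary~\ref{cor:gauss} gives convergence of the finite-dimensional distributions.

Lemma~\ref{lem:MS} and \eqref{eq:cov} also give $\E[|Z(\beta)|^2\one_\Good]\ll\Lambda$, uniformly for bounded $\zeta$. Integrate this over a disc and use the mean value inequality. It follows that the supremum of $|Z(\beta)|/\sqrt\Lambda$ over any fixed disc is bounded in probability. Montel's theorem gives tightness, which completes the proof.
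\end{proof}

\section{Divergence of the raw moments}\label{sec:raw}

The truncation is needed in both problems. The first statement below is a weak form of a result in \cite{SS19}. We give a proof that shows the role of short dual vectors.

\begin{proposition}
Suppose $\frac1n\log V_n\to c\in(0,\infty)$. Then for every sufficiently large $k$, we have $\E|R(V_n)/\sqrt{V_n}|^k\to\infty$. Moreover, $\E[E_n(L,\frac n4)^2]=\infty$ for every $n\ge3$.
\end{proposition}

\begin{proof}
Let $\varphi(x)=e^{-\pi\lambda|x|^2}$ with $\lambda>1$, and put $Y=S\varphi(L^*)=S\wh\varphi(L)$. Both $\E|Y|$ and $\E[Y^2]$ are $O(\lambda^{-n/2})$. Hence so is $\E|Y|^{k/(k-1)}$ for $k\ge2$.

The ball has radius $O_c(\sqrt n)$. For a large fixed $\lambda$, we therefore have $\wh\varphi\ge\lambda^{-n/2}e^{-cn/8}$ on the ball. All terms in \eqref{eq:cov} are nonnegative, so
\[
\E[R(V_n)Y]\ge V_n\lambda^{-n/2}e^{-cn/8}.
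\]
H\"older's inequality gives $(\E|R(V_n)|^k)^{1/k}\gg V_ne^{-cn/8}\lambda^{-n/(2k)}$. For large $k$, this is exponentially larger than $\sqrt{V_n}$.

For the second claim, take $\beta=\frac12$ in \eqref{eq:Zsplit}. The first term is square integrable, and the other two are bounded below. By Siegel's formula, the second moment of $\sum_{v\ne0}a_{1/2}(v)$ is at least $\int_0^\varepsilon du/u=\infty$.
\end{proof}

\section{Technical lemmas}\label{sec:tech}

The first lemma is due to Edmonds and Nash-Williams; see \cite[Chapter 42]{Sch}. Part (2) is the base packing theorem, applied after repeating each vector $\mu_m$ times.

\begin{lemma}\label{lem:matroid}
Let $c_1,\dots,c_k$ be vectors, with ranks and bases as in Section~\ref{sec:setup}.
\begin{enumerate}
\item The largest size of a union of two bases is $\min_{U\subseteq[k]}(2\rk U+|U^c|)$.
\item Let $t$ and $\mu_m$, for $m\in U$, be positive integers. Suppose that
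\[
\sum_{m\in D}\mu_m\ge t\big(\rk U-\rk(U\setminus D)\big)\quad\text{for all }D\subseteq U .
\]
Then there are $t$ bases of $U$ such that each $m$ lies in at most $\mu_m$ of them.
\end{enumerate}
\end{lemma}

Next are the inequalities of Beckner \cite{Be75} and of Brascamp and Lieb \cite{BL76}.

\begin{lemma}\label{lem:analysis}
The following hold for functions on $\R^n$.
\begin{enumerate}
\item If $1<p\le2$ and $\frac1p+\frac1q=1$, then $\nm{\wh f\,}_q\le A_p^n\nm f_p$, where $A_p=(p^{1/p}q^{-1/q})^{1/2}$. In particular, $A_{4/3}=(16/27)^{1/8}$.
\item Let $c_1,\dots,c_k$ be nonzero vectors spanning $\R^d$, and let $\theta_m\in(0,1]$ have sum $d$. Then
\[
\int_{(\R^n)^d}\prod_m|f_m(xc_m)|\,dx\le D^{n/2}\prod_m\nm{f_m}_{1/\theta_m},
\]
where $D$ is the supremum of $\prod_m\lambda_m^{\theta_m}/\det(\sum_m\theta_m\lambda_mc_mc_m^{\mathsf T})$ over all $\lambda_m>0$.
\end{enumerate}
\end{lemma}

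\begin{lemma}\label{lem:bessel}
Let $\nu=n/2$, let $\rho=\rho_n>0$, and put
\[
K_n(h)=n\int_\rho^\infty J_\nu(\nu z)J_\nu(\nu ze^{h/n})\frac{dz}z .
\]
\begin{enumerate}
\item For $z>0$, we have $|J_\nu(\nu z)|\ll n^{-1/3}\max(1,z)^{-1/2}$ and $|J_{\nu-1}(\nu z)|\ll n^{-1/3}$.
\item We have $K_n(0)\sim\frac2\pi\arcsin\min(1,1/\rho)$.
\item If $\rho\to\rho_\infty<\infty$ and $\tau_0=\frac12\max(0,\rho_\infty^2-1)^{1/2}$, then for fixed real $h$,
\[
K_n(h)\to\frac4\pi\int_{\tau_0}^\infty\frac{\cos(h\tau)}{1+4\tau^2}\,d\tau .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use three standard facts. The first is $\sup_{x>0}|J_\nu(x)|\le\nu^{-1/3}$; see \cite{La00}. The second is $n\int_0^\infty J_\nu(x)^2\,dx/x=1$, which is Plancherel's formula for the ball. The third is Debye's approximation \cite[Chapters 10 and 11]{Ol74}: for fixed $\delta>0$, uniformly in $z\ge1+\delta$,
\[
J_\nu(\nu z)=\Big(\frac2{\pi\nu}\Big)^{1/2}\frac{\cos(\nu\phi(z)-\frac\pi4)+O_\delta(1/n)}{(z^2-1)^{1/4}},\qquad
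\phi(z)=\int_1^z\frac{\sqrt{y^2-1}}y\,dy .
\]
Part (1) follows from the first and third facts.

Square Debye's approximation and integrate the oscillating term by parts. For $b\ge1+\delta$, this gives
\begin{equation}\label{eq:tail}
n\int_b^\infty J_\nu(\nu z)^2\frac{dz}z=\frac2\pi\arcsin\frac1b+O_\delta\Big(\frac1{nb}\Big).
\end{equation}
By the second fact, the same integral over $0<z<1+\delta$ is $O(\sqrt\delta)+o(1)$. Part (2) follows on letting $\delta\to0$.

In part (3), these bounds and Cauchy--Schwarz show that the ranges $z<1+\delta$ and $z>1/\delta$ contribute $O(\sqrt\delta)+o(1)$. Uniformly on the remaining range,
\[
\nu\phi(ze^{h/n})-\nu\phi(z)\to\tfrac h2\sqrt{z^2-1}.
\]
Multiply the two cosines, and integrate by parts the term containing the sum of their phases. Letting $n\to\infty$ and then $\delta\to0$, we get
\[
K_n(h)\to\frac2\pi\int_{\max(1,\rho_\infty)}^\infty\frac{\cos(\frac h2\sqrt{z^2-1})}{z\sqrt{z^2-1}}\,dz .
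\]
Now substitute $\tau=\frac12\sqrt{z^2-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGH} M.~Alam, A.~Ghosh and J.~Han. Higher moment formulae and limiting distributions of lattice points. \emph{J. Inst. Math. Jussieu} 23, 2024.

\bibitem{Be75} W.~Beckner. Inequalities in Fourier analysis. \emph{Ann. of Math.} 102:159--182, 1975.

\bibitem{BL76} H.~J. Brascamp and E.~H. Lieb. Best constants in Young's inequality, its converse, and its generalization to more than three functions. \emph{Adv. Math.} 20:151--173, 1976.

\bibitem{Ke17} D.~Kelmer. On the mean square of the remainder for the Euclidean lattice point counting problem. \emph{Israel J. Math.}, 2017.

\bibitem{Ki20} S.~Kim. Random lattice vectors in a set of size $O(n)$. \emph{Int. Math. Res. Not.}, 2020.

\bibitem{La00} L.~J. Landau. Bessel functions: monotonicity and bounds. \emph{J. London Math. Soc.} 61:197--215, 2000.

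\bibitem{Ol74} F.~W.~J. Olver. \emph{Asymptotics and Special Functions}. Academic Press, 1974.

\bibitem{Ro55} C.~A. Rogers. Mean values over the space of lattices. \emph{Acta Math.} 94:249--287, 1955.

\bibitem{Ro56} C.~A. Rogers. The number of lattice points in a set. \emph{Proc. London Math. Soc.} 6:305--320, 1956.

\bibitem{SaSt} P.~Sarnak and A.~Str\"ombergsson. Minima of Epstein's zeta function and heights of flat tori. \emph{Invent. Math.} 165:115--151, 2006.

\bibitem{Sch} A.~Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.

\bibitem{Si45} C.~L. Siegel. A mean value theorem in geometry of numbers. \emph{Ann. of Math.} 46:340--347, 1945.

\bibitem{Sin26} D.~Singhal. Distribution of sandpile groups of random directed bipartite graphs. arXiv:2606.10214, 2026.

\bibitem{So11} A.~S\"odergren. On the Poisson distribution of lengths of lattice vectors in a random lattice. \emph{Math. Z.} 269:945--954, 2011.

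\bibitem{So13} A.~S\"odergren. On the value distribution of the Epstein zeta function in the critical strip. \emph{Duke Math. J.} 162:1--48, 2013.

\bibitem{SS19} A.~Str\"ombergsson and A.~S\"odergren. On the generalized circle problem for a random lattice in large dimension. \emph{Adv. Math.} 345:1042--1074, 2019.

\bibitem{SS22} A.~Str\"ombergsson and A.~S\"odergren. On a mean value formula for multiple sums over a lattice and its dual. Preprint, 2022.

\end{thebibliography}

\end{document}
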